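\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\co}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\ee}{\mathbf e}
\newcommand{\mm}{\mathbf m}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\vol}{\mathrm{vol}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

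\begin{document}

\title[Arithmetic volumes of Siegel varieties]{Arithmetic volumes of polarized Siegel varieties and of Hecke correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the arithmetic volume of the moduli space of polarized abelian varieties depends on the type of the polarization, and we compute the height of every Hecke correspondence on $\cA_g$ relative to that of the diagonal. Both formulas are exact and hold in all dimensions, and their local terms are logarithmic derivatives of Macdonald's spherical functions.
\end{abstract}

\maketitle

\section{Introduction}

The arithmetic volume of a moduli space of abelian varieties changes when the universal object is replaced by an isogenous one. We find the exact change, in every dimension and with no prime excluded, for moduli spaces with a polarization of arbitrary type and for Hecke correspondences.

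\subsection{Arithmetic volumes}
\label{ss:intro volumes}

Fix $g\ge 1$ and put $d=g(g+1)/2$. The Hodge bundle $\omega$ of an abelian scheme of relative dimension $g$ is the line bundle of invariant $g$-forms. We write $\widehat\omega$ when it is given the metric $\|s\|^2=|\int s\wedge\overline s|$.

For positive integers $\delta=(\delta_1\mid\cdots\mid\delta_g)$, let $\cA_{g,\delta}$ be the moduli space over $\Q$ of abelian varieties with a polarization of type $\delta$. In the principal case we write $\cA_g$. The \emph{normalized arithmetic volume} is
\[
h(\cA_{g,\delta})=\frac{\widehat{\vol}(\cA_{g,\delta})}{\vol(\cA_{g,\delta})}
=\frac{\widehat{\deg}(\widehat\omega^{\,d+1})}{\deg(\omega^d)} .
\]
It may be computed on any generically finite cover that is projective over $\Z$ and over which the universal object has a semi-abelian extension; see \S\ref{ss:hodge}.

For $g=1$ this number was found by Bost and K\"uhn \cite{kuhn}, and $\cA_2$ is treated by Jung and von Pippich \cite{JP}. The spaces $\cA_{2,\delta}$ are orthogonal Shimura varieties, whose volumes H\"ormann \cite{hormann} determined up to logarithms of certain bad primes. Our subject is the contribution of the bad primes for all $g$. We take $h(\cA_g)$ as the reference value, and do not evaluate it.

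The answers involve two root systems in $\R^g$. In type $A$ the positive roots are the $\ee_i-\ee_j$ with $i<j$. In type $B$ they are the $\ee_i\pm\ee_j$ with $i<j$, together with the $\ee_i$. Let $\mathcal W$ be the Weyl group and put $\varrho=(g,g-1,\ldots,1)$. For $q>1$ and dominant $\lambda\in\R^g$, set
\begin{equation}\label{R def}
R_\lambda(z)=\sum_{w\in\mathcal W}q^{\langle\lambda,wz\rangle}
\prod_{\alpha>0}\frac{1-q^{-1-\langle\alpha,wz\rangle}}{1-q^{-\langle\alpha,wz\rangle}},
\qquad
\mm(\lambda,q)=\nabla\log_qR_\lambda(z)\big|_{z=\varrho}.
\end{equation}
We write $\mm^A$ or $\mm^B$ according to the type. In all the cases below, this vector has rational entries.

\subsection{Polarization types}

Consider standard Young tableaux $T$ of staircase shape $(g,g-1,\ldots,1)$, and let $T(r,s)$ be the entry in row $r$ and column $s$. For $1\le j<g$ let $\kappa_j$ be the mean, over all such tableaux, of
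\[
\frac12\sum_{r-s=2j-g}T(r,s),
\]
and put $\kappa=\sum_j\kappa_j(\ee_j-\ee_{j+1})$. For $g=2,3,4$ the sequences $(\kappa_j)$ are
\[
\big(\tfrac12\big),\qquad \big(\tfrac{21}{16},\tfrac{21}{16}\big),\qquad
\big(\tfrac{319}{128},\tfrac{209}{64},\tfrac{319}{128}\big).
\]

\begin{bigtheorem}\label{thmA}
For any type $\delta$, put $\mu_p=-(\ord_p\delta_1,\ldots,\ord_p\delta_g)$. Then
\[
h(\cA_{g,\delta})=h(\cA_g)+\sum_{p\mid\delta_g}\big\langle\kappa,\mm^A(\mu_p,p^2)\big\rangle\log p .
\]
In particular $h(\cA_{g,\delta})=\sum_j\kappa_j\log(\delta_{j+1}/\delta_j)+O_g(1)$.
\end{bigtheorem}

For example, when $\delta=(1,\ldots,1,p)$ the theorem reads
\[
h(\cA_{g,\delta})=h(\cA_g)+\frac{(p^2-1)^2}{p^{2g}-1}\sum_{j=1}^{g-1}\kappa_j\,p^{2j-2}\log p,
\]
and for abelian surfaces of type $(1,t)$ it reads
\[
h(\cA_{2,(1,t)})=h(\cA_2)+\frac{\log t}{2}-\sum_{p^n\|t}\frac{p^{2n}-1}{p^{2n-2}(p^4-1)}\log p .
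\]

\subsection{Hecke correspondences}
\label{ss:intro hecke}

An element $\gamma\in\GSp_{2g}(\Q)$ defines a Hecke correspondence $T_\gamma\to\cA_g\times\cA_g$, which carries two metrized Hodge bundles. Its heights are the numbers
\[
h_b(T_\gamma)=\frac{\widehat{\deg}(\widehat\omega_1^{\,d+1-b}\cdot\widehat\omega_2^{\,b})}{\deg(\omega_1^d)},
\qquad 0\le b\le d+1 .
\]
Suppose $\gamma$ has similitude factor $c$, and has elementary divisors $p^{a_1},\ldots,p^{a_{2g}}$ at $p$ with $a_1\ge\cdots\ge a_{2g}$. Let $\lambda_p\in\R^g$ be the vector with entries $a_i-\frac12\ord_p(c)$ for $1\le i\le g$.

A \emph{move} on a vector in $\{\pm1\}^g$ either replaces two adjacent entries $(1,-1)$ by $(-1,1)$, or replaces a final entry $1$ by $-1$. Every path $u_0,u_1,\ldots$ from $(1,\ldots,1)$ to $(-1,\ldots,-1)$ consists of $d$ moves. Let $\sigma_b\in\Q^g$ be the mean of $u_0+\cdots+u_{b-1}$ over all such paths.

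\begin{bigtheorem}\label{thmB}
For every $\gamma$ and $b$,
\[
h_b(T_\gamma)=h(\cA_g)+\sum_p\big\langle\sigma_b,\mm^B(\lambda_p,p)\big\rangle\log p .
\]
In particular, the correspondence $T(p)$ defined by maximal isotropic subgroups of the $p$-torsion satisfies
\[
h_b(T(p))=h(\cA_g)+\frac{\log p}{2}\sum_{i=1}^g\sigma_{b,i}\,\frac{p^{g+1-i}-1}{p^{g+1-i}+1}.
\]
\end{bigtheorem}

For $g=1$ and cyclic isogenies of degree $N$, the sum over $p$ equals
\[
\frac{\log N}{2}-\sum_{p^n\|N}\frac{p^n-1}{p^{n-1}(p^2-1)}\log p .
\]
This is the theorem of Autissier \cite{autissier}, which is the exact counterpart of Cohen's estimate \cite{cohen} for the coefficients of modular polynomials. For $g>1$, upper bounds are known: for the heights of modular equations by Kieffer \cite{kieffer}, and for the heights of the correspondences by \cite[\S5]{likely}. Mean Faltings heights within a single isogeny class are studied in \cite{autissier2}.

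The two theorems are proved in \S\ref{s:final}, in the local forms given by Theorems \ref{thm:local polarization} and \ref{thm:local hecke}.

\subsection{Outline of the proof}

The metrized Hodge bundles of isogenous abelian schemes differ by a vertical divisor and a constant, so the difference of their volumes is an intersection number in the bad fibers. For Shimura curves, Howard \cite[\S2]{howard} evaluates such numbers by describing those fibers. In \S\ref{s:isogenous} we make the same reduction, and obtain for each $p$ a function $h_p$ of $d+1$ lattices in $\Q_p^{2g}$. In our setting the bad fibers become more and more complicated as the lattices move apart. We do not describe them, but characterize $h_p$ by two properties.

In \S\ref{s:averaging} we show that $h_p$ is harmonic up to a constant, for suitable averaging operators on lattices. The correspondences involved are not flat, but the excess components contribute nothing, for dimension reasons. For Theorem \ref{thmA} the constant is a Chern number, by Brokemper's description \cite{brokemper} of the Chow ring of the stack of truncated Barsotti--Tate groups.

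In \S\ref{s:flag} we show that $h_p$ stays within a bounded distance of a similar function attached to the Lagrangian Grassmannian, which we compute by Schubert calculus. The comparison uses Scholze's Hodge--Tate period map \cite{scholze}, in the finite level form due to Pilloni and Stroh \cite{PS}.

In \S\ref{s:final} we check that the expressions in the two theorems have the same two properties. The differences are then bounded harmonic functions, and we prove that they vanish.

\section{Isogenous abelian schemes}
\label{s:isogenous}

In this section we express differences of arithmetic volumes as sums of local terms. We also prove the two dimension estimates that will be needed in \S\ref{s:averaging}.

\subsection{Vertical intersection numbers}
\label{ss:vertical}

Let $Y$ be an integral scheme, projective and flat of relative dimension $d$ over $\Z_{(p)}$ or over the integers of a finite extension of $\Q_p$. We write $Y_s$ for the divisor of $p$, and call a divisor \emph{vertical} if it is supported on $Y_s$. Intersection theory is that of \cite[\S20.1]{fulton}, with rational coefficients.

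For a vertical Cartier divisor $\Delta$ and line bundles $L_i$ on $Y_s$, let $(\Delta\cdot L_1\cdots L_d)$ be the degree of $c_1(L_1)\cdots c_1(L_d)\cap[\Delta]$. By \cite[Theorem 2.4]{fulton}, vertical Cartier divisors satisfy
\begin{equation}\label{commute}
c_1(\co(\Delta))\cap[\Delta']=c_1(\co(\Delta'))\cap[\Delta],\qquad c_1(\co(\Delta))\cap[Y_s]=0
\end{equation}
in the Chow group of $Y_s$.

Fix a line bundle $L$ on $Y$ with $(Y_s\cdot L^d)>0$. A \emph{modification} of $L$ is a bundle $L(\Delta)$ with $\Delta$ vertical. For modifications $L_i=L(\Delta_i)$, put
\[
[L_0,\ldots,L_d]_L=\frac1{(Y_s\cdot L^d)}\sum_{i=0}^d(\Delta_i\cdot L_0\cdots L_{i-1}\cdot L^{d-i}).
\]
By \eqref{commute} this is symmetric in the $L_i$, and hence
\begin{equation}\label{rule}
[L_0(\Delta),L_1,\ldots,L_d]_L-[L_0,L_1,\ldots,L_d]_L=\frac{(\Delta\cdot L_1\cdots L_d)}{(Y_s\cdot L^d)} .
\end{equation}
If $0\le\Delta\le cY_s$ and $L_1,\ldots,L_d$ are nef on $Y_s$, then \eqref{rule} lies between $0$ and $c$. Replacing $L$ by one of its modifications changes the bracket by an additive constant. Pulling back along a generically finite surjection does not change it.

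\subsection{Comparison of Hodge bundles}
\label{ss:hodge}

Let $\K$ be an algebraic closure of the function field of $\cA_g$, and let $A$ be the generic principally polarized abelian variety over $\K$. Let $\Lambda^\circ$ be its adelic Tate module. A choice of roots of unity turns the Weil pairing into a symplectic form $\psi$ on $V_f=\Lambda^\circ\otimes\Q$. Each $\widehat\Z$-lattice $\Lambda\subset V_f$ is the Tate module of an abelian variety $A_\Lambda$ with a quasi-isogeny to $A$.

\begin{definition}
A \emph{model} is a normal integral projective $\Z$-scheme $Y$, together with an embedding of its function field into $\K$ over which $\K$ is algebraic. Models are ordered by domination.
\end{definition}

Fix finitely many lattices. On all sufficiently large models the $A_\Lambda$ extend to semi-abelian schemes, by Gabber's lemma \cite[\S1]{deligne}, and the isogenies between them extend by \cite[I.2.7]{FC}. We keep the same names for the extensions. Let $\Omega_\Lambda$ be the bundle of invariant $1$-forms of $A_\Lambda$, and let $\omega_\Lambda=\det\Omega_\Lambda$. We omit the subscript when $\Lambda=\Lambda^\circ$. As isogenies are \'etale in characteristic $0$, all the $\Omega_\Lambda$ are identified with $\Omega$ on $Y_\Q$.

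We may assume that $Y_\Q$ dominates a smooth toroidal compactification of a Siegel variety. There the Hodge metric is good in the sense of Mumford \cite{mumford}, so arithmetic intersection numbers are defined as in \cite{BKK}. Concretely, one forms the usual number using a smooth metric pulled back from the compactification, and adds the convergent integrals that account for the change of metric. By the projection formula,
\[
h(\Lambda_0,\ldots,\Lambda_d)=\frac{\widehat{\deg}(\widehat\omega_{\Lambda_0}\cdots\widehat\omega_{\Lambda_d})}{\deg(\omega^d|_{Y_\Q})}
\]
does not depend on the model. In this notation $h(\cA_{g,\delta})=h(\Lambda,\ldots,\Lambda)$ for any $\Lambda$ on which $\psi$ has type $\delta$. Likewise $h_b(T_\gamma)$ is the value of $h$ on $d+1-b$ copies of $\Lambda^\circ$ and $b$ copies of $\gamma\Lambda^\circ$.

Let $V_p$ be the $p$-component of $V_f$. We regard a $\Z_p$-lattice $\Lambda\subset V_p$ as an adelic lattice that agrees with $\Lambda^\circ$ away from $p$, and write $\ind(\Lambda)=\log_p[\Lambda:\Lambda^\circ]$, using the generalized index. Working on $Y\otimes\Z_{(p)}$, set
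\begin{equation}\label{hp def}
h_p(\Lambda_0,\ldots,\Lambda_d)=[\omega_{\Lambda_0},\ldots,\omega_{\Lambda_d}]_\omega+\frac12\sum_{i=0}^d\ind(\Lambda_i).
\end{equation}

\begin{proposition}\label{prop:decomposition}
For adelic lattices $\Lambda_0,\ldots,\Lambda_d$ we have
\[
h(\Lambda_0,\ldots,\Lambda_d)=h(\cA_g)+\sum_ph_p(\Lambda_{0,p},\ldots,\Lambda_{d,p})\log p .
\]
The function $h_p$ is invariant under rescaling any one lattice, and under the diagonal action of $\GSp(V_p)$.
\end{proposition}

\begin{proof}
We have $\omega_\Lambda=\omega(\sum_p\Delta_p)$ with $\Delta_p$ supported in characteristic $p$. Isogenies of degree prime to $p$ are \'etale in that characteristic, so $\Delta_p$ depends only on $\Lambda_p$. Pullback by an isogeny of degree $n$ multiplies norms by $\sqrt n$, so the metric of $\widehat\omega_\Lambda$ is $[\Lambda:\Lambda^\circ]^{-1/2}$ times that of $\widehat\omega$. The formula follows by replacing the factors of $\widehat\omega^{\,d+1}$ one at a time.

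Rescaling $\Lambda$ does not change the isomorphism class of $A_\Lambda$. If $\gamma\in\GSp(V_f)$, then $A_{\gamma\Lambda^\circ}$ is again a generic principally polarized abelian variety. As the monodromy group of $A$ is all of $\GSp(\Lambda^\circ)$, some automorphism of $\K$ carries the family $(A_\Lambda)_\Lambda$ to the family $(A_{\gamma\Lambda})_\Lambda$. Thus $h$ has both invariance properties, and hence so does $h_p$.
\end{proof}

From now on $p$ is fixed and $V=V_p$. Lattices are $\Z_p$-lattices in $V$, and models are localized at $p$. We abbreviate $h_p(\Lambda)=h_p(\Lambda,\ldots,\Lambda)$.

\subsection{Dimension estimates}

Suppose $B$ is a semi-abelian scheme and $C\subset B$ is a closed, flat, quasi-finite subgroup. The quotient $B/C$ is a smooth group algebraic space, and it is a semi-abelian scheme if the base is regular of dimension at most one. The co-Lie complex $\ell_C=[\Omega_{B/C}\to\Omega_B]$ depends only on a neighborhood of the identity in $C$, and
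\begin{equation}\label{colie}
\omega_{B/C}\cong\omega_B\otimes\det(\ell_C)^{-1}.
\end{equation}

\begin{lemma}\label{lem:not big}
Suppose the base is a projective variety $Z$ over $\overline\F_p$. Then $\omega_{B/C}$ is nef. If $B$ has relative dimension $g$ and $\dim Z=d+1$, then $\deg(\omega_{B/C}^{d+1})=0$.
\end{lemma}

\begin{proof}
Pull $B/C$ back to a smooth projective curve. The toric part of the generic fiber extends to a subtorus by \cite[I.2.9]{FC}, and dividing by it does not change the degree of the Hodge bundle. The quotient is generically abelian, so this degree is nonnegative by \cite[V.2]{FC}. If the generic fiber of the quotient is isotrivial, the quotient becomes constant on a finite cover, and the degree is $0$.

After an alteration of $Z$, there is a dense open set over which $B/C$ is an extension of a polarized abelian scheme of some dimension $r\le g$ by a torus. By Norman and Oort \cite{NO}, the moduli space of $r$-dimensional abelian varieties in characteristic $p$ with a polarization of any given degree has dimension $r(r+1)/2\le d$. If $\dim Z=d+1$, a general point of $Z$ therefore lies on a curve along which $\omega_{B/C}$ has degree $0$. So this nef bundle is not big, and its top self-intersection vanishes.
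\end{proof}

Let $\cA_g^*$ be the minimal compactification over $\Z_{(p)}$ \cite[V.2.3]{FC}. Its geometric points are the principally polarized abelian varieties of dimension at most $g$, and $\omega$ descends to a $\Q$-line bundle on it. Let $\mathcal I_n\subset\cA_g^*\times\cA_g^*$ be the constructible set of pairs $(B,B')$ that admit an isogeny $B\to B'$ multiplying the polarization by $p^n$.

\begin{lemma}\label{lem:isog dimension}
In characteristic $0$ the first projection of $\mathcal I_n$ has finite fibers. In characteristic $p$ the set $\mathcal I_n$ has dimension at most $d$.
\end{lemma}

\begin{proof}
In characteristic $0$ the group $B[p^n]$ has finitely many subgroups. In characteristic $p$, fix the dimension $r\le g$ of $B$ and its Newton polygon, viewed as a convex function $\nu:[0,2r]\to[0,r]$. These $B$ form a locus of dimension
\[
r(r+1)/2-\sum_{i=1}^r\lceil\nu(i)\rceil
\]
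by \cite{oort}. For fixed $B$, the possible $B'$ are parametrized by a subscheme of finite type of a symplectic Rapoport--Zink space. The dimension of that space is at most $\sum_{i=1}^r\nu(i)$, by \cite{viehmann} for odd $p$ and by \cite[Theorem 3.1]{zhu} in general. Adding the two dimensions gives the claim.
\end{proof}

\section{Averaging over lattices}
\label{s:averaging}

We prove two mean value properties of $h_p$. In both cases the average is computed by a cycle class on the special fiber of a smooth scheme.

\subsection{An excess intersection formula}

Let $S$ be a smooth quasi-projective $\Z_{(p)}$-scheme of pure dimension. Let $\pi:S'\to S$ be projective, and finite over $S_\Q$, with $S'$ flat over $\Z_{(p)}$ and of the same pure dimension as $S$. Fix a line bundle $L$ on $S_s$ and a vertical $\Q$-Cartier divisor $\Delta$ on $S'$, and put $L'=L\otimes\co(\Delta)$ on $S'_s$. Here and below we suppress pullbacks of line bundles. For $1\le b\le d+1$ define
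\[
\xi_b=\pi_*\Big(\sum_{i=0}^{b-1}c_1(L')^ic_1(L)^{b-1-i}\cap[\Delta]\Big)\in\CH^{b-1}(S_s).
\]

Let $Y$ be a model, with a line bundle $L''$ and a morphism $f:Y\to S$. Assume that $\pi$ is \'etale over the image of the generic point of $Y$. Put $Y'=Y\times_SS'$, and let $Y^h\subset Y'$ be the closure of the generic fiber of $Y'\to Y$.

\begin{lemma}\label{lem:excess}
Put $a=d+1-b$, and suppose that $(L')^b(L'')^a$ has degree $0$ on every $(d+1)$-dimensional subvariety of $Y'_s$. Then
\[
\sum_{i=0}^{b-1}\big(\Delta|_{Y^h}\cdot(L')^iL^{b-1-i}(L'')^a\big)=\deg\big(f^*\xi_b\cdot c_1(L'')^a\cap[Y_s]\big).
\]
\end{lemma}

\begin{proof}
As $S$ is smooth, the graph $Y\to Y\times S$ is a regular embedding. Let $f^!$ be flat pullback along $Y\times S\to S$, followed by the refined Gysin map of the graph. This operation commutes with proper pushforward, with Chern classes, and with intersection by Cartier divisors \cite[Chapter 6]{fulton}. Moreover $f^!\xi_b=f^*\xi_b\cap[Y_s]$.

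The class $f^![S']$ is represented by a cycle of absolute dimension $d+1$ on $Y'$. Each component of $Y^h$ occurs once in it, by the \'etaleness assumption. Every other subvariety of that dimension lies in $Y'_s$, because $Y'_\Q\to Y_\Q$ is finite. Thus
\[
f^![S']=[Y^h]+\Xi
\]
with $\Xi$ supported on $Y'_s$. Now apply $f^!$ to the definition of $\xi_b$, and multiply by $c_1(L'')^a$. The cycle $[Y^h]$ contributes the left side of the formula. On $\Xi$, intersection with $\Delta$ is multiplication by $c_1(L')-c_1(L)$, so $\Xi$ contributes the degree of
\[
\big(c_1(L')^b-c_1(L)^b\big)\,c_1(L'')^a\cap\Xi .
\]
The first term vanishes by hypothesis. The second vanishes because $L$ and $L''$ come from $Y_s$, which has dimension $d$.
\end{proof}

\subsection{Subgroups of order $p$}

Let $\mathcal B$ be the stack over $\Z_{(p)}$ of finite locally free commutative group schemes of rank $p^{2g}$, killed by $p$, whose fibers in characteristic $p$ are truncated Barsotti--Tate groups of level $1$ and dimension $g$. It is the quotient by $\mathrm{GL}_{p^{2g}}$ of a quasi-affine scheme of Hopf algebra structures. It is smooth by Grothendieck's lifting theorem \cite[Th\'eor\`eme 4.4]{illusie}, and it has relative dimension $0$.

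By \cite[Theorem D]{brokemper}, the rational Chow ring of $\mathcal B_s$ is generated by the Chern classes of the rank $g$ bundle $\Omega_G$ of invariant differentials of the universal group.

\begin{lemma}\label{lem:extend torsion}
Let $Y$ be a model on which $B=A_\Lambda$ is semi-abelian, and over whose function field all points of $\Gamma=B[p](\K)$ are rational. Then $B[p]$ is an open subgroup of some $G\in\mathcal B(Y)$.
\end{lemma}

\begin{proof}
The group $B[p]$ is flat, separated, and quasi-finite. By Zariski's main theorem, the closure $U_x\subset B[p]$ of a point $x\in\Gamma$ maps isomorphically onto an open subscheme of $Y$. Hence
\[
\mathcal U=\bigsqcup_{x\in\Gamma}U_x\times\{-x\}\subset B[p]\times\Gamma
\]
is a closed subgroup, \'etale over $Y$. The quotient $G=(B[p]\times\Gamma)/\mathcal U$ is flat, separated, and quasi-finite, and so is a scheme. The map $B[p]\to G$ is an \'etale monomorphism, that is, an open immersion.

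Let $y$ be a geometric point of $Y$. The order of $\mathcal U_y$ is the number of points of $\Gamma$ lying in the finite part of $B[p]$ over the strict henselization at $y$, and this is the rank of $B_y[p]$. Thus $G$ has constant rank $p^{2g}$, and so is finite \cite[II.1.19]{DR}. If $y$ has characteristic $p$, then $G_y$ is the product of an \'etale group killed by $p$ and the $p$-torsion of the formal group of $B_y$. Therefore $G\in\mathcal B(Y)$.
\end{proof}

\begin{proposition}\label{prop:harmonic GL}
There is a constant $c$, depending only on $g$ and $p$, with the following property. For every lattice $\Lambda$, the mean of $h_p(\Lambda')$ over the lattices $\Lambda'\supset\Lambda$ with $[\Lambda':\Lambda]=p$ is $h_p(\Lambda)+c$.
\end{proposition}

\begin{proof}
Choose a model $Y$ as in Lemma \ref{lem:extend torsion}, on which all the $A_{\Lambda'}$ are also semi-abelian. A twist of the vector bundle $\co_G$ by a very ample bundle is globally generated. So $\co_G$ is pulled back from a vector bundle $\mathcal V$ on the product of a Grassmannian and a projective space. Let $S$ be the scheme of Hopf algebra structures on $\mathcal V$ that define objects of $\mathcal B$. It is quasi-projective and smooth over $\mathcal B$, and $G$ defines a morphism $f:Y\to S$.

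Let $S'$ be the closure of the generic fiber of the projective $S$-scheme that classifies subgroups $C$ of rank $p$ in the universal group. It is finite \'etale over $S_\Q$. As $C$ is \'etale in characteristic $0$, the bundle $\det(\ell_C)$ has a canonical section, whose divisor $D$ is vertical. We apply Lemma \ref{lem:excess} with
\[
L=\det\Omega_G,\qquad\Delta=-D,\qquad b=d+1 .
\]
On $Y'_s$ the bundle $L'$ is the Hodge bundle of $B/(C\cap B[p])$, by \eqref{colie}. Hence the hypothesis holds, by Lemma \ref{lem:not big}.

The components of $Y^h$ are birational to $Y$, and are indexed by the lattices $\Lambda'$. On the normalization of such a component we have $\omega_{\Lambda'}=\omega_\Lambda(-D)$. Indeed, this can be checked at points of codimension one, where $B/(C\cap B[p])$ is the unique semi-abelian extension of $A_{\Lambda'}$. By \eqref{rule} and \eqref{hp def}, the lemma now gives
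\begin{equation}\label{sum is chern}
\sum_{\Lambda'}\Big(h_p(\Lambda')-h_p(\Lambda)-\frac{d+1}2\Big)=\frac{\deg(f^*\xi_{d+1}\cap[Y_s])}{(Y_s\cdot\omega^d)} .
\end{equation}

The formation of $S'$ and $D$ commutes with smooth base change, so $\xi_{d+1}$ is the pullback of a class in $\CH^d(\mathcal B_s)$ defined by the same formula. By Brokemper's theorem, that class is a polynomial in the Chern classes of $\Omega_G$, and the polynomial depends only on $g$ and $p$. The numerator in \eqref{sum is chern} is therefore a fixed Chern number of $\Omega_\Lambda|_{Y_s}$. By flatness it can be computed on $Y_\Q$, where $\Omega_\Lambda=\Omega$. Thus the right side of \eqref{sum is chern} depends on neither $\Lambda$ nor $Y$.
\end{proof}

\subsection{Symplectic isogenies}

Call a lattice \emph{principal} if it lies in the $\GSp(V)$-orbit of $\Lambda^\circ$. Two principal lattices $\Lambda$ and $\Lambda'=\gamma\Lambda$ have a \emph{relative position} $\lambda$, which is read off from the elementary divisors as in \S\ref{ss:intro hecke}. Put
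\[
H_b(\Lambda,\Lambda')=h_p(\underbrace{\Lambda,\ldots,\Lambda}_{d+1-b},\underbrace{\Lambda',\ldots,\Lambda'}_{b}).
\]
By Proposition \ref{prop:decomposition} and the Cartan decomposition, this depends only on $\lambda$, and we also denote it by $H_b(\lambda)$. Note that $H_b(0)=0$.

\begin{proposition}\label{prop:harmonic Sp}
Fix $\lambda$, and principal lattices $\Lambda''$ and $\Lambda$. The mean of $H_b(\Lambda'',\Lambda')$, over the homothety classes of principal lattices $\Lambda'$ in position $\lambda$ relative to $\Lambda$, is $H_b(\Lambda'',\Lambda)+H_b(\lambda)$.
\end{proposition}

\begin{proof}
We may assume that $b\ge1$, that $\Lambda=\Lambda^\circ\subset\Lambda''$, and that the $\Lambda'$ all contain $\Lambda^\circ$ with the same index. Let $S$ be a smooth projective toroidal compactification over $\Z_{(p)}$ of the Siegel variety with a fine level structure prime to $p$ \cite[IV.6.7, V.5.8]{FC}, and let $L=\omega$. The lattices $\Lambda'$ define a finite \'etale cover of the interior of $S_\Q$, and the varieties $A_{\Lambda'}$ map this cover to $\cA_g^*$. Let $S'$ be the normalization of $S\times\cA_g^*$ in the cover.

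Every point of $S'$ is a specialization of a generic point along a discrete valuation ring. An isogeny of semistable principally polarized abelian varieties induces an isogeny, with the same multiplier, between the abelian parts of their reductions \cite[II.2]{FC}. So the image of $S'$ in $\cA_g^*\times\cA_g^*$ lies in some $\mathcal I_n$, and $S'_\Q\to S_\Q$ is finite by Lemma \ref{lem:isog dimension}. The Hodge bundle pulled back from the second factor becomes $\omega_{\Lambda'}$ on large models. It therefore has the form $\omega(\Delta)$, for a vertical $\Q$-Cartier divisor $\Delta$ on $S'$.

Take a model $Y$ that dominates $S$ and is large enough for $\Lambda''$ and all the $\Lambda'$, and put $L''=\omega_{\Lambda''}$. The bundles $L''$ and $L'$ are pulled back along a morphism $Y'_s\to\cA_g^*\times\cA_g^*$. Composing isogenies shows that its image lies in some $\mathcal I_{n'}$. The image has dimension at most $d$ by Lemma \ref{lem:isog dimension}, so Lemma \ref{lem:excess} applies. Together with \eqref{rule} it gives
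\[
\sum_{\Lambda'}\Big(H_b(\Lambda'',\Lambda')-H_b(\Lambda'',\Lambda)-\frac b2\,\ind(\Lambda')\Big)
=\frac{\deg\big(f^*\xi_b\cdot c_1(\omega_{\Lambda''})^{a}\cap[Y_s]\big)}{(Y_s\cdot\omega^d)} .
\]
By \eqref{commute} we may replace $\omega_{\Lambda''}$ by $\omega$ on the right. So the left side is unchanged if $\Lambda''$ is replaced by $\Lambda$, and this is the claim.
\end{proof}

\section{The Lagrangian Grassmannian}
\label{s:flag}

Let $F$ be the variety over $\Q_p$ of Lagrangian subspaces of $V$. It has dimension $d$. A \emph{model of $F$} is a normal projective flat $\Z_p$-scheme with generic fiber $F$.

For a lattice $\Lambda$, write $\Lambda^*\subset V^*$ for the dual lattice. On every sufficiently large model of $F$, the Pl\"ucker coordinates in $\bigwedge^g\Lambda^*$ generate a line bundle $L_\Lambda$ extending $\co_F(1)$. In analogy with \eqref{hp def}, put
\[
h^F(\Lambda_0,\ldots,\Lambda_d)=[L_{\Lambda_0},\ldots,L_{\Lambda_d}]_{L_{\Lambda^\circ}}+\frac12\sum_{i=0}^d\ind(\Lambda_i).
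\]
We will show that $h_p-h^F$ is bounded, and then compute $h^F$ in the two cases we need.

\subsection{The Hodge--Tate map}

The constructions of this subsection follow \cite[\S III.3]{scholze} and \cite[\S1]{PS}. We include proofs because we need them on projective models.

Let $Y$ be a model on which $A$ is semi-abelian, and let $U\subset Y_\Q$ be the open set over which $A$ is abelian. The normalization of $U$ in the field generated by $A[p^\infty](\K)$ is a limit of finite \'etale covers. A \emph{test point} is a $\overline\Q_p$-point of this normalization. It determines a point $y\in Y(\overline\Z_p)$, and an identification of $V$ with the rational Tate module of $A_y$. We will repeatedly use the following principle.

\begin{itemize}
\item[$(*)$] Let $Y^0\subset Y$ be open. A regular function $t$ on $Y^0_\Q$ is regular on $Y^0$ if $|t(y)|\le1$ at all test points $y\in Y^0(\overline\Z_p)$.
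\end{itemize}

Indeed, otherwise $t$ has a pole along a component of $Y_s$, by normality. Then $1/t$ vanishes at a general closed point of that component. By flatness this point is the reduction of a test point, at which $|t|>1$.

At a test point, each $\ell\in\Lambda^*$ defines a homomorphism from the $p$-divisible group of the Raynaud extension of $A_{\Lambda,y}$ to $\mu_{p^\infty}$. Pulling back the invariant differential of $\mathbb G_m$ gives the Hodge--Tate map
\[
\alpha_y:V^*\otimes\C_p\to\Omega_y\otimes\C_p ,
\]
which does not depend on $\Lambda$. Its kernel is the annihilator of a Lagrangian subspace $\theta(y)\in F(\C_p)$, the Hodge--Tate filtration \cite[\S III.3]{scholze}. By a theorem of Fargues \cite{fargues}, the cokernel of the integral Hodge--Tate map is killed by $p^{1/(p-1)}$ if $p$ is odd, and by $4$ if $p=2$; see also \cite[\S1]{PS}. We use only the consequence that, as $\co_{\C_p}$-modules,
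\begin{equation}\label{fargues}
p^2\,\Omega_{\Lambda,y}\subset\alpha_y(\Lambda^*\otimes\co_{\C_p})\subset\Omega_{\Lambda,y}
\end{equation}
for all $\Lambda$ and $y$.

\begin{lemma}\label{lem:finite HT}
Fix $n$. On every sufficiently large model there is a homomorphism $\alpha_n:(\Lambda^\circ)^*\to H^0(Y,\Omega/p^n\Omega)$ that specializes to $\alpha_y$ modulo $p^n$ at every test point.
\end{lemma}

\begin{proof}
Assume that the $p^n$-torsion of $A$ is rational over the function field of $Y$. Each $\ell\in(\Lambda^\circ)^*$ then defines a character $A[p^n]\to\mu_{p^n}$ over the generic point. It extends over $Y_\Q$, where $A[p^n]$ is normal. It extends over the generic points of $Y_s$, by Cartier duality applied to the finite part of $A[p^n]$ over the henselian local rings. As $A[p^n]$ is flat over the normal scheme $Y$, the character extends everywhere. Let $\alpha_n(\ell)$ be the pullback of the invariant differential of $\mathbb G_m$.
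\end{proof}

A form $P$ of degree $k$ in the Pl\"ucker coordinates gives an element $P(\alpha_y)\in\omega_y^k\otimes\C_p$.

\begin{lemma}\label{lem:approximation}
Let $P_0,\ldots,P_r$ be forms of degree $k$ over $\Q_p$ with no common zero on $F$. Let $M\subset\mathbb P^r_{\Z_p}$ be the closure of the image of $F$, and fix $N\ge1$. On every sufficiently large model $Y$ there are a modification $\mathcal L$ of $\omega^k$ and a morphism
\[
f:Y\otimes\Z/p^N\Z\to M,\qquad f^*\co(1)\cong\mathcal L/p^N\mathcal L,
\]
with the following properties. At each test point $y$, the $P_i(\alpha_y)$ generate $\mathcal L_y$, and $f(y)$ is the reduction modulo $p^N$ of the image of $\theta(y)$.
\end{lemma}

\begin{proof}
After a common rescaling, the $P_i$ are integral with respect to $\Lambda^\circ$. By the Nullstellensatz and \eqref{fargues}, there is an $e$ such that the $\co_{\C_p}$-span of the $P_i(\alpha_y)$ contains $p^e\omega_y^k$ for all $y$. Put $n=N+e$. Let $J$ be the ideal containing $p^n$ for which $J\omega^k/p^n\omega^k$ is generated by the $P_i(\alpha_n)$.

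After a normalized blow-up we may assume that $J$ is invertible, and then $p^e\in J$ by $(*)$. Put $\mathcal L=J\omega^k$. Since $p^n\omega^k\subset p^N\mathcal L$, the $P_i(\alpha_n)$ define generating sections of $\mathcal L/p^N\mathcal L$, and hence a morphism to $\mathbb P^r$. It has the required values at test points. The equations of $M$ hold modulo $p^N$ at all test points, and so hold modulo $p^N$ on $Y$, by $(*)$.
\end{proof}

We use the lemma in two ways. First, applied to a basis of $\bigwedge^g\Lambda^*$, it gives a modification $\omega_\Lambda^\flat$ of $\omega$ that is nef on $Y_s$. By \eqref{fargues} and $(*)$,
\begin{equation}\label{flat bound}
p^{2g}\omega_\Lambda\subset\omega_\Lambda^\flat\subset\omega_\Lambda .
\end{equation}
Second, $F$ is projectively normal and its Picard group is generated by $\co_F(1)$, so every model $M$ of $F$ arises as in the lemma. We thus obtain morphisms $f:Y\otimes\Z/p^N\Z\to M$. By $(*)$ they are determined by their values at test points, and so they are compatible as $M$ varies. If $L_\Lambda$ is defined on $M$, then $f^*L_\Lambda\cong\omega_\Lambda^\flat$ on $Y_s$.

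\subsection{Comparison of intersection numbers}

Although $f$ exists only modulo $p^N$, it can be used to pull back vertical divisors. Let $E$ be a Cartier divisor on an open set $M^0\subset M$, with $0\le E\le eM_s$ for some $e<N$. A local equation $t$ of $E$ satisfies $tt'=p^e$ for some $t'$. Lifts of $f^*t$ and $f^*t'$ to $Y$ then have product $p^e$ times a unit, near $Y_s$. Hence the subscheme $f^{-1}(E)$ is a vertical Cartier divisor $f^*E$ on the open set $Y_\Q\cup f^{-1}(M^0)$.

The transition functions of $f^*E$ agree modulo $p^{N-e}$ with those pulled back from $E$. So on $Y_s$, the bundle $\co(f^*E)$ and its canonical section are the pullbacks of $\co(E)$ and its canonical section. At a test point $y$, local equations of $f^*E$ and $E$ have the same valuations at $y$ and $\theta(y)$, and by $(*)$ this characterizes $f^*E$. In particular $f^*$ is additive, and $f^*M_s=Y_s$.

By adding multiples of $M_s$ and taking $N$ large, we can in this way pull back any given finite set of vertical Cartier divisors. Comparing at test points shows that
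\begin{equation}\label{flat pullback}
L_{\Lambda'}=L_\Lambda(E)\quad\Longrightarrow\quad\omega^\flat_{\Lambda'}=\omega^\flat_\Lambda(f^*E).
\end{equation}

\begin{lemma}\label{lem:constant degree}
Fix a model $M$ of $F$, and finitely many vertical Cartier divisors $E$ on it. For $N$ and $Y$ sufficiently large, there is an $a\in\Q$ such that $f_*[f^*E]=a[E]$ for all of them.
\end{lemma}

\begin{proof}
For each component $Z$ of $M_s$ define $a_Z$ by
\[
f_*[Y_s]=\sum_Za_Z\,\ord_Z(p)\,[Z].
\]
Near the generic point of $Z$, every vertical divisor is a multiple of the Cartier divisor $Z$. So the coefficient of $Z$ in $f_*[f^*E]$ is $a_Z\,\ord_Z(E)$, and we must show that the $a_Z$ are all equal.

The argument uses finitely many auxiliary models of $F$. We choose $N$ and $Y$ to serve all of them, and also a model dominating them. A morphism of models is an isomorphism over the generic points of the special fiber of its target. Hence $a_Z$ depends only on the valuation $\ord_Z$, and not on the model on which it appears.

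Suppose that two components $Z$ and $Z'$ meet in a regular open subset of some model, and restrict everything to that subset. By \cite[Theorem 2.4]{fulton},
\[
f^*Z\cdot[f^*Z']=f^*Z'\cdot[f^*Z]\in\CH_{d-1}\big(f^{-1}(Z\cap Z')\big).
\]
Pushing forward gives $a_{Z'}\,Z\cdot[Z']=a_Z\,Z'\cdot[Z]$ in $\CH_{d-1}(Z\cap Z')$. This vector space has the components of $Z\cap Z'$ as a basis, and $Z\cdot[Z']=Z'\cdot[Z]$ is a nonzero element of it. Therefore $a_Z=a_{Z'}$.

Let $M_0$ be the Lagrangian Grassmannian of $\Lambda^\circ$. It is smooth over $\Z_p$, with irreducible special fiber $Z_0$. Fix $Z$, and define models $M_i$ inductively. Let $x_i$ be the center of $\ord_Z$ on $M_i$. If it has codimension at least two, let $M_{i+1}$ be the normalized blow-up of its closure. By induction, $M_i$ is regular at $x_i$, and $x_i$ lies on $Z_i$. Indeed, $M_{i+1}$ is then regular above $x_i$, and the fiber above $x_i$ lies in a unique exceptional divisor $Z_{i+1}$. This divisor meets the strict transform of $Z_i$ above $x_i$, so $a_{Z_{i+1}}=a_{Z_i}$.

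By a lemma of Zariski \cite[Theorem 5.2]{artin}, this process extracts any divisorial valuation after finitely many steps. Thus $a_Z=a_{Z_0}$.
\end{proof}

\begin{theorem}\label{thm:bounded}
For all lattices $\Lambda_0,\ldots,\Lambda_d$,
\[
\big|h_p(\Lambda_0,\ldots,\Lambda_d)-h^F(\Lambda_0,\ldots,\Lambda_d)\big|\le2g(d+1).
\]
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:constant degree} to $M_s$ and to the divisors relating the $L_{\Lambda_i}$ to $L_{\Lambda^\circ}$. Here $a\ne0$, because $a\,(M_s\cdot L_{\Lambda^\circ}^d)=(Y_s\cdot\omega^d)>0$. The projection formula and \eqref{flat pullback} then give
\[
[L_{\Lambda_0},\ldots,L_{\Lambda_d}]_{L_{\Lambda^\circ}}
=[\omega^\flat_{\Lambda_0},\ldots,\omega^\flat_{\Lambda_d}]_{\omega^\flat}
=[\omega^\flat_{\Lambda_0},\ldots,\omega^\flat_{\Lambda_d}]_\omega-[\omega^\flat,\ldots,\omega^\flat]_\omega .
\]
The $\omega^\flat_\Lambda$ are nef on $Y_s$, and so are the $\omega_\Lambda$, by Lemma \ref{lem:not big}. By \eqref{rule} and \eqref{flat bound}, removing the symbols $\flat$ increases each of the last two brackets by an amount between $0$ and $2g(d+1)$. The theorem follows.
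\end{proof}

\subsection{Schubert calculus}

Fix a basis $v_1,\ldots,v_{2g}$ of $\Lambda^\circ$ in which the planes $\langle v_{2i-1},v_{2i}\rangle$ are mutually orthogonal and $\psi(v_{2i-1},v_{2i})=1$. We use the standard properties of Schubert varieties, for which see \cite{brion}. The next proof is a variant of the degeneration of the diagonal described there.

\begin{proposition}\label{prop:flag hecke}
Let $\Lambda'$ be a principal lattice in position $\lambda$ relative to $\Lambda^\circ$. The value of $h^F$ on $d+1-b$ copies of $\Lambda^\circ$ and $b$ copies of $\Lambda'$ is $\langle\sigma_b,\lambda\rangle$.
\end{proposition}

\begin{proof}
We may choose the basis so that $\Lambda'=\gamma\Lambda^\circ$, where $\gamma$ multiplies $v_{2i-1}$ by $p^{c+\lambda_i}$ and $v_{2i}$ by $p^{c-\lambda_i}$. Then $\ind(\Lambda')=-2gc$.

Let $\overline F$ be the Lagrangian Grassmannian over $\F_p$. Its torus fixed points are indexed by $u\in\{\pm1\}^g$: the Lagrangian $u$ contains $v_{2i-1}$ if $u_i=1$, and contains $v_{2i}$ otherwise. Let $x_u$ be the corresponding Pl\"ucker coordinate. Write $u\le u'$ if $u'$ is obtained from $u$ by moves. This is the Bruhat order, and $u\le u'$ implies $\langle\lambda,u\rangle\ge\langle\lambda,u'\rangle$. Let $X_u$ and $X^u$ be the opposite Schubert varieties whose fixed points are those $\le u$ and those $\ge u$, respectively. The coordinate $x_u$ vanishes nowhere on the open cell of either one.

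Take a model $M$ on which $L=L_{\Lambda^\circ}$ and $L'=L_{\Lambda'}=L(\Delta)$ are defined. The two Pl\"ucker maps give a morphism $M_s\to\overline F\times\overline F$, where the second factor is identified using $\gamma$. The pushforward of $[M_s]$ is the specialization of the class of the graph of $\gamma^{-1}$. It is therefore the class of the diagonal,
\begin{equation}\label{diagonal}
\sum_w[X^w\times X_w].
\end{equation}
The pushforward of each component $Z$ of $M_s$ is a nonnegative combination of Schubert classes. So it involves only classes that occur in \eqref{diagonal}.

Put $t_Z=\ord_Z(\Delta)/\ord_Z(p)-gc$. We claim that $t_Z=\langle\lambda,w\rangle$ whenever $[X^w\times X_w]$ occurs in the pushforward of $Z$. Let the generic point of $Z$ map to the open cell of $X^u\times X_{u'}$. At this point $x_u$ generates $L$, and $p^{-gc-\langle\lambda,u\rangle}x_u$ is a section of $L'$. Hence $t_Z\ge\langle\lambda,u\rangle$. Similarly $p^{-gc-\langle\lambda,u'\rangle}x_{u'}$ generates $L'$, and $x_{u'}$ is a section of $L$. Hence $t_Z\le\langle\lambda,u'\rangle$. On the other hand, the Chow group of $X^u\times X_{u'}$ is spanned by its Schubert subvarieties, so $u\le w\le u'$. We obtain
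\[
t_Z\ge\langle\lambda,u\rangle\ge\langle\lambda,w\rangle\ge\langle\lambda,u'\rangle\ge t_Z,
\]
which proves the claim.

It follows that
\[
\big((\Delta-gcM_s)\cdot(L')^jL^{d-j}\big)=\sum_{\dim X_w=j}\langle\lambda,w\rangle\deg(X^w)\deg(X_w).
\]
In Chevalley's formula, a move that exchanges two entries has multiplicity $2$, and a move that changes the last entry has multiplicity $1$. Every path contains exactly $g$ moves of the second kind. So $\deg(X^w)\deg(X_w)$ is $2^{d-g}$ times the number of paths through $w$, and $\deg F$ is $2^{d-g}$ times the number of all paths. After division by $\deg F$, the last display is thus the mean of $\langle\lambda,u_j\rangle$. Now sum over $0\le j<b$.
\end{proof}

Every lattice is an orthogonal sum of planes on which the values of $\psi$ generate $p^{-\mu_1}\Z_p,\ldots,p^{-\mu_g}\Z_p$, for unique integers $\mu_1\ge\cdots\ge\mu_g$. We call $\mu$ the \emph{type} of the lattice. The lattices of a given type form a single orbit under $\mathrm{Sp}(V)$.

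\begin{proposition}\label{prop:flag polarization}
If $\Lambda$ has type $\mu$, then $h^F(\Lambda,\ldots,\Lambda)=\langle\kappa,\mu\rangle$.
\end{proposition}

\begin{proof}
Let $\Ch$ be a Chow form of $F$. It is a polynomial in $d+1$ linear forms $\ell_0,\ldots,\ell_d\in\bigwedge^gV^*$, and it is invariant under $\mathrm{Sp}(V)$. Let $\|\Ch\|_\Lambda$ be its Gauss norm in the coordinates given by a basis of $\bigwedge^g\Lambda^*$, where $|p|=1/p$. The identification of the Chow line with the Deligne pairing \cite[Theorem 1.4]{zhang} gives
\begin{equation}\label{chow height}
\deg(F)\cdot[L_\Lambda,\ldots,L_\Lambda]_{L_{\Lambda^\circ}}=\log_p\|\Ch\|_\Lambda-\log_p\|\Ch\|_{\Lambda^\circ}.
\end{equation}
If $\Ch$ is rescaled to have norm $1$, its reduction is the Chow form of the special fiber, viewed as a cycle, of the closure of $F$ in $\mathbb P(\bigwedge^g\Lambda)$.

All of this is compatible with finite extensions of $\Q_p$. For any decreasing $\mu\in\Q^g$, let $\Lambda_\mu$ be the lattice, over a suitable extension, with basis vectors $p^{-\mu_i/2}v_{2i-1}$ and $p^{-\mu_i/2}v_{2i}$. By the invariance of $\Ch$, it suffices to treat these lattices.

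Let $x_I$ be the Pl\"ucker coordinates of $\Lambda^\circ$, indexed by the $g$-element subsets $I\subset\{1,\ldots,2g\}$. Give the coefficient of $x_I$ in each $\ell_k$ the weight
\[
w(I)=\frac12\sum_{i=1}^g\big(1-|I\cap\{2i-1,2i\}|\big)\ee_i
=\frac12\sum_{j=1}^{g-1}\big(j-|I\cap\{1,\ldots,2j\}|\big)(\ee_j-\ee_{j+1}).
\]
Normalize $\Ch$ so that $\|\Ch\|_{\Lambda^\circ}=1$, and decompose it by weights as $\sum_\chi\Ch_\chi$. As $\ind(\Lambda_\mu)=\sum_i\mu_i$, formula \eqref{chow height} becomes
\begin{equation}\label{max formula}
\deg(F)\cdot h^F(\Lambda_\mu,\ldots,\Lambda_\mu)=\max_\chi\big(\log_p\|\Ch_\chi\|_{\Lambda^\circ}+\langle\chi,\mu\rangle\big).
\end{equation}
The weights that attain the maximum are exactly those occurring in the Chow form of the special fiber.

Suppose first that $\mu$ is strictly decreasing. The $2j$-form $p^{\mu_1+\cdots+\mu_j}\psi^{\wedge j}/j!$ is integral on $\Lambda_\mu$, and it reduces to the determinant in the first $2j$ coordinates. It vanishes on any $2j$ vectors of which $j+1$ lie in one Lagrangian. So the reduction of any Lagrangian projects to the first $2j$ coordinates with rank at most $j$.

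Order the subsets $I$ by comparing their elements in increasing order. Let $\Sigma_I$ be the Schubert variety in the Grassmannian on which $x_J=0$ unless $J\ge I$. The rank conditions say that the special fiber is supported on
\[
\Sigma=\Sigma_{\{1,3,\ldots,2g-1\}}.
\]
This variety is irreducible of dimension $d$, so the special fiber is a multiple of it. It is stable under the diagonal torus, so its Chow form has a single weight $\chi(\Sigma)$. The maximum in \eqref{max formula} is therefore attained at $\chi=\deg(F)\,\chi(\Sigma)/\deg\Sigma$. By continuity it is attained there for all decreasing $\mu$, including $\mu=0$. Hence
\[
h^F(\Lambda_\mu,\ldots,\Lambda_\mu)=\langle\chi(\Sigma),\mu\rangle/\deg\Sigma .
\]

By Pieri's formula, the divisor of $x_I$ on $\Sigma_I$ is the sum of the $\Sigma_J$ with $J$ covering $I$. Substituting $\ell_0=x_I$ into the Chow form of $\Sigma_I$ gives the Chow form of this divisor, so
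\[
\chi(\Sigma_I)=\deg(\Sigma_I)\,w(I)+\sum_J\chi(\Sigma_J).
\]
By induction, $\chi(\Sigma)/\deg\Sigma$ is the mean of $\sum_{I\in\mathcal C}w(I)$ over the maximal chains $\mathcal C$ between $\{g+1,\ldots,2g\}$ and $\{1,3,\ldots,2g-1\}$.

These chains correspond to standard tableaux of staircase shape. Starting from $\{g+1,\ldots,2g\}$, the step numbered $T(r,s)$ lowers the $r$-th smallest element to $g+r-s$. At each stage, $j-|I\cap\{1,\ldots,2j\}|$ is the number of boxes with $r-s=2j-g$ whose step has not yet been taken. Its sum along the chain is therefore $\sum_{r-s=2j-g}T(r,s)$. Thus $\chi(\Sigma)/\deg\Sigma=\kappa$.
\end{proof}

\section{Arithmetic volumes of Siegel varieties}
\label{s:final}

We now combine \S\ref{s:averaging} and \S\ref{s:flag} to determine the local terms.

\subsection{Spherical functions}

Recall $R_\lambda$ and $\mm(\lambda,q)$ from \eqref{R def}, and put $\Phi_\lambda(z)=R_\lambda(z)/R_\lambda(\varrho)$. The function $R_0$ is constant, so $\mm(0,q)=0$.

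\begin{lemma}\label{lem:m bounded}
In both types, $\mm(\lambda,q)=\lambda+O_g(1/q)$, uniformly for dominant $\lambda$ and $q\ge2$.
\end{lemma}

\begin{proof}
Write the $w$-th term of \eqref{R def} as $q^{\langle\lambda,wz\rangle}c_w(z)$. Each $\langle\alpha,w\varrho\rangle$ is a nonzero integer. If $w\ne1$ then one of them is $-1$, so $c_w(\varrho)=0$. Therefore
\[
\mm(\lambda,q)=\lambda+\sum_{w\in\mathcal W}q^{\langle\lambda,w\varrho-\varrho\rangle}\,\frac{\nabla c_w(\varrho)}{c_1(\varrho)\log q}.
\]
The exponents are nonpositive, and $c_1(\varrho)\ge1$. At a nonzero integer $k$, the function $(1-q^{-1-k})/(1-q^{-k})$ is $O(1)$, and its derivative in $k$ is $O(q^{-1}\log q)$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:m type B}
Proposition \ref{prop:harmonic Sp} remains true if $H_b$ is replaced by $\mm^B(\,\cdot\,,p)$, viewed as a function of the relative position.
\end{lemma}

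\begin{proof}
The roots of type $B$ are the coroots of $\mathrm{PGSp}_{2g}$, and $\varrho$ is half the sum of the positive roots of that group. Take $q=p$. By Macdonald's formula \cite{macdonald1}, \cite[Theorem 4.2]{casselman}, the map $\lambda\mapsto\Phi_\lambda(z)$ is the zonal spherical function with parameter $z$. Its functional equation says that the mean of its values on the pairs $(\Lambda'',\Lambda')$ equals its value on $(\Lambda'',\Lambda)$ times $\Phi_\lambda(z)$. Now differentiate at $z=\varrho$, where all the values are $1$.
\end{proof}

For decreasing $\mu\in\Z^g$, let $\mu^{(i)}$ be the decreasing rearrangement of $\mu+\ee_i$. Put
\[
\pi_i=q^{\varrho_i}/(q^{\varrho_1}+\cdots+q^{\varrho_g}).
\]

\begin{lemma}\label{lem:m type A}
We have $\sum_i\pi_i\,\mm^A(\mu^{(i)},q)=\mm^A(\mu,q)+(\pi_1,\ldots,\pi_g)$.
\end{lemma}

\begin{proof}
In the variables $q^{z_i}$, the function $R_\mu$ is the unnormalized Hall--Littlewood polynomial with parameter $1/q$ of \cite[III.1]{macdonald2}. In this normalization, the Pieri rule \cite[III (3.2)]{macdonald2} reads
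\[
(q^{z_1}+\cdots+q^{z_g})\,R_\mu=\sum(1+q^{-1}+\cdots+q^{i-k})\,R_{\mu+\ee_i},
\]
where the sum is over the maximal blocks $\mu_i=\cdots=\mu_k$ of equal entries. Since $R_\mu(\varrho)=q^{\langle\mu,\varrho\rangle}c_1(\varrho)$, this is equivalent to
\[
(q^{z_1}+\cdots+q^{z_g})\,\Phi_\mu(z)=\sum_{i=1}^gq^{\varrho_i}\,\Phi_{\mu^{(i)}}(z).
\]
Now differentiate at $z=\varrho$.
\end{proof}

\subsection{The case of Hecke correspondences}

By Proposition \ref{prop:decomposition}, the following result implies Theorem \ref{thmB}.

\begin{theorem}\label{thm:local hecke}
For all $b$ and $\lambda$ we have $H_b(\lambda)=\langle\sigma_b,\mm^B(\lambda,p)\rangle$.
\end{theorem}

\begin{proof}
Let $\eta(\lambda)$ be the difference of the two sides. It is bounded, by Theorem \ref{thm:bounded}, Proposition \ref{prop:flag hecke}, and Lemma \ref{lem:m bounded}. Starting from $\Lambda^\circ$, take $n$ independent uniformly random steps, each of relative position $\lambda$. By Proposition \ref{prop:harmonic Sp} and Lemma \ref{lem:m type B}, the mean of $\eta$ at the position of the endpoint relative to $\Lambda^\circ$ is $n\,\eta(\lambda)$. As $n$ is arbitrary, $\eta(\lambda)=0$.
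\end{proof}

For $T(p)$ we have $\lambda=(\frac12,\ldots,\frac12)$. This weight is minuscule, so $R_\lambda$ is proportional to $\prod_i(p^{z_i/2}+p^{-z_i/2})$. This gives the second formula of Theorem \ref{thmB}.

\subsection{The case of polarization types}

The lattice defining $\cA_{g,\delta}$ has type $\mu_p$ at $p$. So the formula of Theorem \ref{thmA} follows from Proposition \ref{prop:decomposition} and the next result. The estimate in Theorem \ref{thmA} then follows from Lemma \ref{lem:m bounded}, because $\sum_pp^{-2}\log p$ converges.

\begin{theorem}\label{thm:local polarization}
If $\Lambda$ has type $\mu$, then $h_p(\Lambda)=\langle\kappa,\mm^A(\mu,p^2)\rangle$.
\end{theorem}

\begin{proof}
Put $q=p^2$, and let $\eta(\mu)$ be the difference of the two sides. It is bounded, by Theorem \ref{thm:bounded}, Proposition \ref{prop:flag polarization}, and Lemma \ref{lem:m bounded}. Also $\eta(0)=0$.

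Write $\Lambda$ as an orthogonal sum of planes $\Pi_1,\ldots,\Pi_g$, as in the definition of its type. A lattice containing $\Lambda$ with index $p$ has the form $\Lambda'=\Lambda+p^{-1}\Z_px$ with $x\in\Lambda\smallsetminus p\Lambda$. Let $\Pi_i$ be the first plane in which $x$ is nonzero modulo $p$. There are $(q-1)q^{g-i}$ such classes $x$ modulo $p$, so the index $i$ occurs with probability $\pi_i$.

We may take $x$ in $\Pi_i\oplus\cdots\oplus\Pi_g$. There is an $x'\in\Pi_i$ with $\psi(x,x')=p^{-\mu_i}$, and the plane spanned by $x$ and $x'$ splits off orthogonally from this sum. Hence $\Lambda'$ has type $\mu^{(i)}$.

Proposition \ref{prop:harmonic GL} and Lemma \ref{lem:m type A} now show that $\sum_i\pi_i\,\eta(\mu^{(i)})-\eta(\mu)$ does not depend on $\mu$. As $\eta$ is bounded, iterating shows that this constant is $0$. So $\eta$ is a bounded harmonic function for the Markov chain that sends $\mu$ to $\mu^{(i)}$ with probability $\pi_i$. It remains to prove that such a function is constant.

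Let $C=\sup|\eta|$, and extend $\eta$ by zero to all of $\Z^g$. Let $S_n$ be the random walk on $\Z^g$ that starts at $0$ and takes the step $\ee_i$ with probability $\pi_i$. Fix $\varepsilon>0$. Since $\pi_1>\cdots>\pi_g$, the strong law of large numbers gives an integer $K$ such that, with probability at least $1-\varepsilon$,
\[
S_{n,i}-S_{n,i+1}>-K\qquad\text{for all $n$ and $i$}.
\]
Call $\mu$ \emph{deep} if $\mu_i-\mu_{i+1}\ge K$ for all $i$. On the event above, the chain started at a deep $\mu$ coincides with $\mu+S_n$ for all time. Therefore
\[
\big|\eta(\mu)-\mathbb E\,\eta(\mu+S_n)\big|\le2C\varepsilon\qquad\text{for all }n .
\]

Let $\mu$ and $\mu'$ be deep, and put $n'=n+\sum_i(\mu_i-\mu'_i)$. By the local limit theorem for the multinomial distribution, the total variation distance between the laws of $\mu+S_n$ and $\mu'+S_{n'}$ tends to $0$ as $n\to\infty$. Hence $|\eta(\mu)-\eta(\mu')|\le4C\varepsilon$.

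From any state, the chain reaches a deep state by choosing $i=1$ for $(g-1)K$ steps, then $i=2$ for $(g-2)K$ steps, and so on. It therefore reaches a deep state almost surely. By optional stopping, the value of $\eta$ at any state is an average of its values at deep states. So its values at any two states differ by at most $4C\varepsilon$. As $\varepsilon$ is arbitrary and $\eta(0)=0$, we conclude that $\eta=0$.
\end{proof}

\begin{remark}
Hironaka and Sato \cite{HS} showed that the spherical functions on the space of nondegenerate alternating forms over $\Q_p$ are Hall--Littlewood polynomials with parameter $p^{-2}$. In their terms, Theorem \ref{thm:local polarization} says that the local arithmetic volume is the derivative of the spherical function at the trivial representation. The direction $\kappa$ of differentiation does not depend on $p$.
\end{remark}

\end{document}
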